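\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{obs}{Remark}[section]

\title{Codimension One Expansive Homeomorphisms and the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an expansive homeomorphism without wandering points of a closed manifold of dimension $n\geq 3$. We prove that if one local stable or unstable set has topological dimension $n-1$, then $f$ is conjugate to a linear Anosov diffeomorphism of $\T^n$. Neither periodic points nor differentiability are assumed. For $n=3$ we show that the condition on the dimension always holds. We also prove, with no assumption on wandering points, that the three-sphere admits no expansive homeomorphism.
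\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected topological manifold of dimension $n$. A homeomorphism $f$ of $M$ is expansive if two different orbits never stay within some fixed distance of each other for all time. Anosov diffeomorphisms and pseudo-Anosov maps are the basic examples. Hiraide \cite{H2} and Lewowicz \cite{L2} proved that on surfaces there are no others, up to conjugacy. In particular there is none on $S^2$.

In higher dimensions, classification results have needed hypotheses which provide stable and unstable manifolds to start from. Vieitez \cite{V1} proved that for $n=3$, if the topologically hyperbolic periodic points are dense, then $f$ is conjugate to a linear Anosov diffeomorphism. In \cite{V2} he used Pesin theory to reach the same conclusion for $C^{1+\theta}$ diffeomorphisms with $\Omega(f)=M$. Artigue, Brum and Potrie \cite{ABP} extended the first result to every $n\geq3$, assuming in addition that one of those periodic points has codimension one. Their theorem is a topological counterpart of the theorem of Franks \cite{F} and Newhouse \cite{N}.

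Without such hypotheses the picture is different. Franks and Robinson \cite{FR} constructed an expansive diffeomorphism of a three-manifold with wandering points. Artigue \cite{A2} modified it to obtain a local stable set which is not locally connected. Whether $S^3$ admits an expansive homeomorphism is recorded as an open problem in \cite{A2}.

In this paper we remove the hypothesis on periodic points from the theorem of \cite{ABP}. We only ask that $\Omega(f)=M$ and that a single local stable or unstable set, which a priori is just a compact set, has dimension $n-1$. For $n=3$ we prove that such a set always exists. This classifies the expansive homeomorphisms of three-manifolds with $\Omega(f)=M$. Most of the argument does not use recurrence, and it also settles the problem of the three-sphere.

The main step is to show that if an unstable set separates $M$ locally, then a stable continuum of uniform size crosses it from one side to the other. It follows that the $(n-1)$-dimensional cycles carried by unstable sets form a compact space with a product structure. These cycles take the place of the invariant manifolds of periodic points.

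Several ideas come from earlier work. The crossing property and its use to obtain local connectedness are modelled on the surface case \cite{H2,L2}. From \cite{V1,ABP} we take the plan of ordering the separating sets, showing that there are finitely many singularities, and removing them because a point does not disconnect a leaf of dimension at least two. The pairing of boundary leaves in Section \ref{sec3} imitates the theory of smooth expanding attractors \cite{Ply}.

\subsection{Definitions and statement of results}

\begin{defi}
A homeomorphism $f$ of a compact metric space $(X,d)$ is \emph{expansive} if there is $\alpha>0$ such that $\sup_{m\in\Z}d(f^mx,f^my)\leq\alpha$ implies $x=y$.
\end{defi}

We write $\Omega(f)$ for the nonwandering set. The stable set $W^s(x)$ consists of the $y$ with $d(f^mx,f^my)\to0$ as $m\to+\infty$. The local stable set $W^s_\eps(x)$ consists of the $y$ with $d(f^mx,f^my)\leq\eps$ for all $m\geq0$. Unstable sets are the stable sets of $f^{-1}$. With $\dim$ denoting topological dimension, put
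\[
\dim^sf=\sup_x\dim W^s_\eps(x),\qquad \dim^uf=\sup_x\dim W^u_\eps(x).
\]
These numbers are the same for all small $\eps$. On $M$ there are no Lyapunov stable points for $f$ or $f^{-1}$ \cite{L1}. So local stable and unstable sets are nowhere dense, and both numbers are at most $n-1$.

\begin{teo}\label{teo1}
Let $f\colon M\to M$ be an expansive homeomorphism with $n\geq3$ and $\Omega(f)=M$. If $\dim^sf=n-1$ or $\dim^uf=n-1$, then $M$ is homeomorphic to $\T^n$ and $f$ is conjugate to a linear Anosov diffeomorphism.
\end{teo}

This contains the main result of \cite{ABP}, because dense periodic points give $\Omega(f)=M$ and a topologically hyperbolic point of codimension one has a stable or unstable $(n-1)$-disc. None of the three hypotheses can be dropped. This is shown, respectively, by pseudo-Anosov maps, the example of \cite{FR}, and the product of two pseudo-Anosov maps.

\begin{teo}\label{teo2}
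If $f$ is an expansive homeomorphism of a compact metric space $X$, then $\dim X\leq\dim^sf+\dim^uf$.
\end{teo}

\begin{cor}
An expansive homeomorphism of a closed connected three-manifold with no wandering points is conjugate to a linear Anosov diffeomorphism of $\T^3$.
\end{cor}

\begin{proof}
By Theorem \ref{teo2} one of $\dim^sf$, $\dim^uf$ equals $2$, so Theorem \ref{teo1} applies.
\end{proof}

In the next result wandering points are allowed.

\begin{teo}\label{teo3}
A closed three-manifold $M$ with $H^1(M;\Z_2)=0$ admits no expansive homeomorphism.
\end{teo}

\begin{cor}
There is no expansive homeomorphism of $S^3$, nor of any closed three-manifold with finite fundamental group.
\end{cor}

\begin{proof}
A lift to the compact universal cover would be expansive, contrary to Theorem \ref{teo3}.
\end{proof}

Section \ref{secsep} contains the proofs of Theorem \ref{teo2} and of the crossing property. Section \ref{secwalls} introduces the space of cycles. In Section \ref{seccod} we obtain a uniform local product structure under the hypotheses of Theorem \ref{teo1}, and the Appendix deduces the conjugacy. Theorem \ref{teo3} is proved in Section \ref{sec3}.

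\section{Separation properties}\label{secsep}

\subsection{Dimension of stable and unstable sets}

We use Artigue's self-similar metric \cite[Theorem 2.3]{A1}, a refinement of Fathi's hyperbolic metric. After rescaling, it is a compatible metric $d$ for which there is $\lambda>1$ with
\begin{equation}\label{ss}
\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}=\lambda\, d(x,y)\quad\text{if }d(x,y)\leq20 .
\end{equation}
On each unstable set the formula $d^u(x,y)=\lim_{m\to\infty}\lambda^md(f^{-m}x,f^{-m}y)$ defines a metric, which $f$ multiplies by $\lambda$. An unstable set with this metric is called a \emph{leaf}. By \eqref{ss}, $d^u=d$ whenever $d^u\leq20$, and the closed $d^u$-ball of radius $r\leq20$ about $x$ is $W^u_r(x)$. We write $W^u_r(x)$ for this ball for every $r$, and $D_r(x)$ for the open ball. Closed balls are compact. The relation $d^u\leq r$ is closed, and $d^u$ is continuous on it. The same applies to stable leaves and $d^s$. Balls for $d$ are written $B(x,r)$. By expansivity,
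\begin{equation}\label{one}
W^s_{10}(x)\cap W^u_{10}(y)\ \text{ has at most one point.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{teo2}]
Let $k=\dim^sf+\dim^uf$, which we may assume finite. Recall that a compact metric space has dimension at most $k$ if and only if every continuous map from it to $\R^{k+1}$ is a uniform limit of maps without zeros \cite[Chapter VI]{HW}.

Put $d_N=\lambda^Nd$ and $\Psi_N=(f^{-N},f^N)\colon X\to X\times X$, with the maximum metric on the product. By \eqref{ss}, $\Psi_N$ is an isometry on each $d_N$-ball of radius $10$.

\emph{Claim.} Given $\Lambda,\eps>0$ there are $\Lambda',\eps'>0$ such that, for all large $N$, every $\Lambda$-Lipschitz map $g$ from a unit ball of $(X,d_N)$ to $\R^{k+1}$ is within $\eps$ of a $\Lambda'$-Lipschitz map $g'$ with $|g'|\geq\eps'$.

Otherwise there are $N_j\to\infty$, unit balls $B_j$ with centres $x_j$, and maps $g_j$ for which $\Lambda'=j$, $\eps'=1/j$ fail. For large $j$ the $g_j$ are uniformly bounded, since $g'=g_j$ fails. Extend $g_j\circ\Psi_{N_j}^{-1}$ to uniformly Lipschitz maps $G_j$ on $X\times X$. Along a subsequence $G_j\to G$ and $\Psi_{N_j}(x_j)\to(p,q)$. The sets $\Psi_{N_j}(B_j)$ accumulate only on $Y=W^s_1(p)\times W^u_1(q)$, and $\dim Y\leq k$. So there is a Lipschitz map $G'$ within $\eps/2$ of $G$ with no zeros on $Y$. Then $G'\circ\Psi_{N_j}$ works for large $j$. This contradiction proves the claim.

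Take a maximal $\frac12$-separated set in $(X,d_N)$. Since $X\times X$ is compact, each ball of radius $3$ contains at most $l$ of its points, with $l$ independent of $N$. Split the set into $l$ classes so that points in the same class are at least $3$ apart.

Let $g\colon (X,d)\to\R^{k+1}$ be Lipschitz. The Lipschitz constant of $g_0=\lambda^Ng$ for $d_N$ does not depend on $N$. Suppose that $g_i$ is $\Lambda_i$-Lipschitz and that $|g_i|\geq\eps_i$ on the balls of radius $\frac12$ about the points of the first $i$ classes, where $0<\eps_i\leq1$. Apply the claim with $(\Lambda_i,\eps_i/2)$ on the unit balls about the next class. Interpolate with $g_i$, using a $2$-Lipschitz cutoff equal to $1$ on the balls of radius $\frac12$. This gives $g_{i+1}$, with constants $\Lambda_{i+1},\eps_{i+1}$ independent of $N$.

For large $N$ we obtain a map $g_l$ without zeros such that $|\lambda^{-N}g_l-g|\leq l\lambda^{-N}$. Lipschitz maps are dense, so $\dim X\leq k$.
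\end{proof}

\subsection{Cycles and colourings}

From now on $f$ is an expansive homeomorphism of $M$ and $n\geq3$. Unless otherwise stated, $H_*$ is Borel--Moore homology with coefficients in $\Z_2$ (see \cite[Chapter V]{B}). It restricts to open subsets and pushes forward under proper maps.

A \emph{cycle} on an open subset $U$ of an unstable leaf is an element $z\in H_{n-1}(U)$. Leaves have dimension at most $n-1$, so cycles form a sheaf. The support $|z|$ is closed in $U$, and $z$ comes from a unique class on $|z|$. We write $fz$ for $f_*z$.

A \emph{cell} is an open subset of $M$ homeomorphic to $\R^n$ and of diameter less than $1/4$. If $Y$ is a proper closed subset of a cell $B$, there is an exact sequence
\[
0\to H_n(B)\to H_n(B\setminus Y)\to H_{n-1}(Y)\to0 .
\]
So a class in $H_{n-1}(Y)$ is the same as a locally constant function $B\setminus Y\to\Z_2$, up to an additive constant. We call this function its \emph{colouring}. It extends to a locally constant function off the support. If $Y$ is nowhere dense, both colours accumulate at every point of the support. Enlarging $Y$ or shrinking $B$ corresponds to restricting the colouring.

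Fix $\rho>0$ and cells $B_x\supset B(x,3\rho)$, so small that if $B_x$ meets $B_y$ or $f(B_y)$ then the union of the two sets lies in a cell. The set $W^u_1(x)\cap B_x$ is closed in $B_x$ and open in the leaf. Thus a cycle $z$ defined on $D_{1/2}(x)$ colours $B_x$. This is the colouring of $z$ \emph{at $x$}, and we say that $z$ \emph{separates} points of different colours. By the choice of the $B_x$, colourings at nearby points of a leaf agree, up to a constant, where both are defined. In the same sense, $f$ carries the colouring of $z$ at $x$ to that of $fz$ at $fx$.

Local unstable sets are nowhere dense and vary upper semicontinuously. By compactness, for each $\delta>0$ there is $\eta>0$ such that for all $x$
\begin{equation}\label{por}
B(x,\delta)\ \text{contains a point at distance more than $\eta$ from } W^u_1(x).
\end{equation}

\begin{lema}\label{homot}
For each $\sigma\in(0,1/4)$ there is $\delta>0$ with the following property. Let $z$ be a cycle defined around $W^u_1(x)$, let $S=|z|\cap W^u_1(x)$, and let $h\colon S\to M$ be continuous and move points at most $\delta$. Then $z$ and $h_*z$ give the same colouring of $\{w\in B_x:d(w,S)>\sigma\}$. This also holds with integer coefficients.
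\end{lema}

\begin{proof}
Since $M$ is a compact ANR, for small $\delta$ there is a homotopy $H\colon S\times[0,1]\to M$ from the inclusion to $h$ which moves points at most $\sigma$. The open set $H^{-1}(B_x)$ lies in $(S\cap D_1(x))\times[0,1]$, where $z\times0$ and $z\times1$ are homologous. It is mapped properly to $\{w\in B_x:d(w,S)\leq\sigma\}$. So $z$ and $h_*z$ define the same class on that set.
\end{proof}

\subsection{Stable continua cross cycles}

The rest of the paper depends on the next result. The point is that $r$ does not depend on the cycle.

\begin{prop}\label{cross}
Let $z$ be a cycle defined around $W^u_1(x)$, let $x\in|z|$ and $0<r\leq\rho/\lambda$. There is a continuum $C\subset W^s_r(x)$ containing $x$ and two points $a,b$, both at distance $r$ from $x$, which are separated by $z$.
\end{prop}

\begin{proof}
Choose $\delta<r/2$ so that any two points of a ball $B(y,2\delta)$ are joined by an arc in $B(y,r)$. Let $\eta<\delta/8$ satisfy \eqref{por} for the radius $\delta/4$. Call a point of $B(y,\delta)$ \emph{deep} if its distance from $W^u_1(y)$ exceeds $\eta$. Let $B\ni x$ be an arbitrarily small cell, identified with $\R^n$, and put $P=W^u_1(x)\cap B$.

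\emph{Step 1. For every large $N$ there is $y\in f^N(P)$ such that $f^Nz$ separates two deep points of $B(y,\delta)$.}

Suppose this fails for arbitrarily large $N$. We show that $f^Nz$ then bounds a thin region, which can be collapsed onto the leaf.

Let $L=W^u(f^Nx)$. Take the disjoint union of the balls $B(y,\delta/4)$, $y\in L$, and glue two of them along their intersection when $d^u(y,y')\leq1$. If two balls are actually glued then $d^u(y,y')<\delta/2$, so the gluing relation is transitive. The result is a Hausdorff $n$-manifold $T$. It contains $L$ as a closed subset, whose trace on the ball of $y$ is $W^u_1(y)\cap B(y,\delta/4)$.

Fix round open balls $x\in B'\Subset B''\Subset B$. Let $T'\subset T$ be the union of the balls with centre in $f^N(P\cap B'')$. On each of these, normalize the colouring of $f^Nz$ so that deep points have colour $0$. If the balls of $y$ and $y'$ are glued, then $B(y,\delta/4)$ contains a point which is deep for both. Hence the normalized colourings agree on overlaps.

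Let $O\subset T'\setminus L$ be the set of points of colour $1$, and let $Y=O\cup(L\cap T')$, which is closed in $T'$. The boundary of the fundamental class of $O$ is the restriction of $f^Nz$ to $L\cap T'$, because this is true locally. Thus $f^Nz$ vanishes in $H_{n-1}(Y)$. Also, every point of $Y$ lies in the ball of some $y'\in L$, at distance at most $\eta$ from $y'$.

The sets $f^{-N}(W^u_\delta(y))$, $y\in f^N(P\cap B'')$, have diameter tending to $0$, and lie in $P$ for large $N$. On the ball of each such $y$, use Tietze's theorem to extend $f^{-N}|_L$ to a map into the convex hull of $f^{-N}(W^u_\delta(y))$. Patch these maps with a partition of unity. We get a continuous $g\colon T'\to B$ which equals $f^{-N}$ on $L\cap T'$ and sends the ball of $y$ to within $\theta_N$ of $f^{-N}y$, where $\theta_N\to0$.

For large $N$ the map $g\colon Y\cap g^{-1}(B')\to B'$ is proper. Indeed, let $w_i\in Y$ with $g(w_i)$ in a compact subset of $B'$, and let $y_i'\in L$ be within $\eta$ of $w_i$ as above. The points $f^{-N}y'_i$ stay in a compact subset of $P\cap B''$. So a subsequence of $y_i'$ converges in $L$ to some $y'\in f^N(P\cap B'')$. Since $\eta<\delta/8$, a further subsequence of $w_i$ converges in the ball of $y'$.

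The image $Z$ of this proper map is closed in $B'$, contains $P\cap B'$, and lies within $\theta_N$ of $P$. Pushing forward, we see that $z|_{P\cap B'}$ vanishes in $H_{n-1}(Z)$. That is, the colouring of $z$ is constant on $B'\setminus Z$. But $x\in|z|$, so $B'\setminus P$ contains two points of different colours, and for large $N$ neither is in $Z$. This contradiction completes Step 1.

\emph{Step 2. Pulling back an arc.}

Choose $\eta'>0$ so that any point within $\eta'$ of a point $w$ is joined to $w$ by an arc in $B(w,\eta)$. By compactness and nowhere density of local unstable sets, there is $m$ such that every ball of radius $\eta'$ contains two points whose images under some $f^{-i}$, $0\leq i\leq m$, are more than $2r$ apart.

Take $N>m$ and $y$ as in Step 1. Put $y_j=f^{-j}y$ and $e_j(w)=d(f^{-j}w,y_j)$. Moving the two deep points by less than $\eta'$ does not change their colours. So we may assume that each satisfies $e_i>r$ for some $i\leq m$. Join them by an arc $\gamma_0\subset B(y,r)$.

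We construct subarcs $\gamma_0\supset\gamma_1\supset\dots\supset\gamma_N$ such that:
\begin{itemize}
\item $e_j\leq r$ on $\gamma_j$;
\item the ends of $f^{-j}\gamma_j$ are separated by $f^{N-j}z$ at $y_j$;
\item each end of $\gamma_j$ is an end of $\gamma_0$ or satisfies $e_j=r$.
\end{itemize}
Given $\gamma_j$, the arc $f^{-j-1}\gamma_j$ lies within $\lambda r$ of $y_{j+1}$ and its ends have different colours. If $w\in\gamma_j$ and $f^{-j-1}w\in W^u_1(y_{j+1})$, then $e_{j+1}(w)=e_j(w)/\lambda<r$. By compactness, such $w$ lie in finitely many components of $\gamma_j\cap\{e_{j+1}<r\}$, and the colour is constant on each remaining interval. So one of these components has ends of different colours. Let $\gamma_{j+1}$ be its closure. An end of $\gamma_j$ with $e_j=r\geq e_{j-1}$ has $e_{j+1}=\lambda r$ by \eqref{ss}, so it is not in $\gamma_{j+1}$. This gives the third property.

Since $N>m$, both ends of $f^{-N}\gamma_N$ are at distance $r$ from $y_N\in P$. They are separated by $z$, and the first $N$ iterates of this arc stay within $r$ of those of $y_N$. Now let $B$ shrink to $x$ and $N\to\infty$. A Hausdorff limit of the arcs is a continuum $C\subset W^s_r(x)$, and we may assume that the ends converge to points $a,b$ at distance $r$ from $x$. By \eqref{one} these are not in $W^u_1(x)$, so they are still separated by $z$. Hence $C$ meets $W^u_1(x)$, necessarily at $x$.
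\end{proof}

We call $C$ a \emph{crossing} of size $r$ with \emph{ends} $a,b$. The points of $C\setminus\{x\}$ of either colour, together with $x$, form a continuum.

\section{Product structure for walls}\label{secwalls}

In the rest of the paper we assume $\dim^uf=n-1$. In Theorems \ref{teo1} and \ref{teo3} this holds after replacing $f$ by $f^{-1}$ if necessary (in the second case, by Theorem \ref{teo2}).

\begin{defi}
A \emph{wall} is a nonzero cycle on a whole unstable leaf. Let $\W$ be the set of pairs $(x,z)$ where $z$ is a wall and $x\in|z|$. We say that $(x_k,z_k)\to(x,z)$ if $x_k\to x$ and, for each $m\in\Z$, the colourings of $f^mz_k$ at $f^mx_k$ converge to that of $f^mz$ at $f^mx$, pointwise on $B(f^mx,\rho)\setminus W^u_1(f^mx)$ and up to constants.
\end{defi}

A point outside $W^u_1(x)$ has a connected neighbourhood which misses $W^u_1(x_k)$ for large $k$. So the convergence of colourings is uniform on compact sets and can be tested on a countable dense set. Thus $\W$ is a second countable Hausdorff space, on which $f$ acts as a homeomorphism. Supports of walls always carry the leaf topology.

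\begin{lema}\label{compact}
The space $\W$ is compact and nonempty. If $(x_k,z_k)\to(x,z)$, $y_k\in|z_k|$, $y_k\to y$ and $d^u(x_k,y_k)$ is bounded, then $(y_k,z_k)\to(y,z)$.
\end{lema}

\begin{proof}
Let $z_k$ be a cycle on $D_{R_k}(x_k)$, with $x_k\in|z_k|$ and $R_k\to\infty$ (we allow $R_k=\infty$). By a diagonal argument we may assume that $x_k\to x$ and that for each $m$ the colourings converge to a locally constant function. The limits define cycles on the balls $D_\rho(f^mx)$, compatible under $f$. These glue to a cycle $z$ on $W^u(x)$. The ends of crossings of size $r$ at $x_k$ accumulate on two points outside $W^u_1(x)$, at distance $r$ from $x$, which are separated by $z$. As $r$ is arbitrarily small, $x\in|z|$. This proves compactness.

By Alexandroff's theorem \cite{Al}, a compact set of dimension $n-1$ in an $n$-manifold separates some small open coordinate ball. So there is a nonzero cycle $z$ on an open subset of some leaf. Applying the previous paragraph to $(f^kx,f^kz)$, with $x\in|z|$, shows that $\W\neq\emptyset$.

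For the last statement, let $(y,z')$ be a limit point of $(y_k,z_k)$. For large $m$, the colourings of $f^{-m}z$ and $f^{-m}z'$ on $B(f^{-m}x,\rho/2)$ are limits of the same sequence. So $z=z'$ on $D_{\lambda^m\rho/2}(x)$ for all large $m$.
\end{proof}

\begin{prop}\label{hol}
Let $(x_k,z_k)\to(x,z)$ and $R>3$. For large $k$ there are embeddings $h_k\colon|z|\cap W^u_R(x)\to|z_k|$ such that, uniformly in $y$,
\[
d^s(y,h_k(y))\to0,\qquad d^u(x_k,h_k(y))\to d^u(x,y).
\]
Moreover $(h_k)_*z=z_k$ on $D_{R-3}(x_k)$. In particular, the image of $h_k$ contains $|z_k|\cap D_{R-3}(x_k)$.
\end{prop}

\begin{proof}
Let $r=\rho/(4\lambda)$ and consider
\[
E=\{w: d^s(w,y)=r\text{ for some }y\in W^u_{\rho/4}(x)\}.
\]
This is a compact subset of $B(x,\rho)\setminus W^u_1(x)$. So for large $k$ the colourings of $z_k$ and $z$ agree on $E$. A crossing of size $r$ at any $y\in|z|\cap W^u_{\rho/4}(x)$ must then meet $|z_k|\cap W^u_1(x_k)$. Let $h_k(y)$ be the point of intersection. By \eqref{one} and compactness, $h_k$ is well defined, continuous and injective, and tends uniformly to the inclusion. Doing this at $f^{-m}(x,z)$, with $\lambda^m\rho/4\geq R$, and conjugating by $f^m$ gives $h_k$ on the required domain.

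For large $k$ the cycle $c_k=z_k+(h_k)_*z$ is defined on $D_{R-1}(x_k)$, and $|c_k|\subset|z_k|$. Suppose that along a subsequence there are $y_k\in|c_k|\cap D_{R-3}(x_k)$, with $y_k\to y$. The colourings of $z_k$ at $y_k$ converge to that of $z$ at $y$ by Lemma \ref{compact}. So do those of $(h_k)_*z$, by Lemma \ref{homot}. Hence the colouring of $c_k$ is eventually constant on each compact subset of $B(y,\rho)\setminus W^u_1(y)$. But by Proposition \ref{cross}, $c_k$ separates two points at stable distance $r$ from $y_k$, and for large $k$ these lie in a fixed such compact set. This is a contradiction.
\end{proof}

We call the maps $h_k$ \emph{holonomies}. By \eqref{one}, applied after iterating backwards, a holonomy which fixes one point is the identity.

\begin{lema}\label{conn}
The support of a wall is locally connected, connected and not compact.
\end{lema}

\begin{proof}
Let $x\in|z|$ and $Q=|z|\cap W^u_2(x)$. Suppose infinitely many components of $Q$ meet $W^u_{\rho/4}(x)$. Then $Q$ splits into arbitrarily many disjoint clopen sets $Q_i$, each meeting that ball. Let $c_i$ be the cycle on $D_2(x)$ which equals $z$ near $Q_i$ and is zero elsewhere. Proposition \ref{cross}, applied to $c_i+c_j$, shows that the $c_i$ give pairwise different colourings of the set $E$ above. This is impossible, as $E$ meets only finitely many components of $B_x\setminus W^u_1(x)$. So the component of $x$ in $Q$ is a neighbourhood of $x$ in $|z|$. Applying this to $f^m(x,z)$ gives arbitrarily small connected neighbourhoods. Thus $|z|$ is locally connected.

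Now let $f^{-m}(x,z)\to(x',z')$ along a subsequence, and let $V$ be a small connected neighbourhood of $x'$ in $|z'|$. By Proposition \ref{hol}, for large $m$ in the subsequence,
\begin{equation}\label{engulf}
\text{any given compact subset of $|z|$ lies in } f^mh_m(V)\subset|z| .
\end{equation}
So $|z|$ is connected. The set $V$ is not a point, because a point does not separate a cell. Hence the leaf diameter of $f^mh_m(V)$ tends to infinity.
\end{proof}

A subset of $\W$ is \emph{saturated} if together with $(x,z)$ it contains $(y,z)$ for all $y\in|z|$. By Lemma \ref{compact} and Proposition \ref{hol}, the closure of a saturated set is saturated. A \emph{minimal set} is a minimal nonempty closed saturated set. Let $\W_0$ be the closure of the union of all minimal sets. It is nonempty, compact, saturated and $f$-invariant. Let $A\subset M$ be its image under $(x,z)\mapsto x$.

Fix $(x,z)$. For $(x',z')$ close to it, let $\tau(x',z')$ be the point of $W^s_1(x)\cap W^u_1(x')$, that is, the image of $x$ under holonomy. The map $\tau$ is continuous.

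\begin{lema}\label{perfect}
If $(x,z)\in\W_0$, then $\tau$ takes uncountably many values on each neighbourhood of $(x,z)$ in $\W_0$.
\end{lema}

\begin{proof}
Let $\mathcal M$ be a minimal set meeting the interior of the neighbourhood. Call $(y,c)\in\mathcal M$ \emph{isolated} if all nearby $(y',c')\in\mathcal M$ have $y'\in W^u_1(y)$, that is, if the holonomies to them are the identity. The isolated elements form an open saturated subset of $\mathcal M$. It is not all of $\mathcal M$: by Lemma \ref{conn} there is a sequence $(y_k,c)$ in $\mathcal M$ with $d^u(y_k,y_l)>2$ for $k\neq l$, and its limit points are not isolated. So there are no isolated elements. The fibres of $\tau$ therefore have empty interior in $\mathcal M$, and Baire's theorem gives the result.
\end{proof}

\section{Codimension one case}\label{seccod}

\subsection{Ordering of plaques}

Fix $(x,z)\in\W_0$, a small cell $B\ni x$, and a crossing $C\subset B$ at $x$ with ends $a,b$. Let $\U$ be a small compact neighbourhood of $(x,z)$ in $\W_0$. All its walls separate $a$ from $b$, so $K=\tau(\U)$ is a compact subset of $C$.

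For $t\in K$ choose an element of $\U$ with $\tau=t$. Let $z_t$ be its wall and $h_t$ the holonomy, with $R=6$. Since $h_t(y)$ is the point of $W^s_1(y)\cap W^u_7(t)$, it depends only on $(t,y)$, and does so continuously. We have $h_x=\mathrm{id}$ and $(h_t)_*z=z_t$ on $W^u_2(t)$. Define the \emph{plaque}
\[
P_t=|z_t|\cap W^u_1(t)\cap B .
\]
The colouring of $z_t$ splits $B\setminus P_t$ into two open sets $P_t^-\ni a$ and $P_t^+\ni b$, the lower and the upper side.

\begin{prop}\label{box}
If $B$ is small enough, $0<\eps<1$, and $\U$ is small enough depending on both, then the following hold.
\begin{enumerate}
\item There is a linear order on $K$, inducing its topology, such that $t<t'$ implies $P_t\cup P_t^-\subset P_{t'}^-$ and $P_{t'}\cup P_{t'}^+\subset P_t^+$.
\item On the set $\Sigma=B\setminus(P^-_{\min K}\cup P^+_{\max K})$ there is a continuous map $\pi\colon\Sigma\to|z|\cap W^u_1(x)$ with $w\in W^s_\eps(\pi(w))$.
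\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $V\subset W^u_{\rho/4}(x)$ be a connected neighbourhood of $x$ in $|z|$. For small $B$ and $\U$ we have $P_t\subset h_t(V)$. If $t\neq t'$, then $h_t(V)$ misses $W^u_1(t')$ by \eqref{one}. So $P_t$ lies on one side of $P_{t'}$.

Define $t<t'$ to mean $t\in P_{t'}^-$. In that case $C\cap(P_{t'}\cup P_{t'}^+)$ is a continuum which contains $t'$ and $b$ and misses $P_t$, so $t'\in P_t^+$. In the same way $t\in P_{t'}^+$ implies $t'\in P_t^-$. Thus exactly one of $t<t'$, $t'<t$ holds.

If $t<t'$, the open set $P_t^-\cap P_{t'}^+$ equals $(P_t\cup P_t^-)\cap(P_{t'}\cup P_{t'}^+)$, which is closed in $B$. So it is empty. This gives the inclusions, and hence transitivity. The rays $K\cap P_t^\pm$ are open and $K$ is compact, so the order induces the topology of $K$.

(2) If $w$ is on one of the two extreme plaques $P_t$, take $\pi(w)=h_t^{-1}(w)$. For the other points we show that the region between these plaques stays thin under iteration.

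Take $\sigma>0$ much smaller than $\eps$, $\rho$ and $d(a,W^u_1(x))$. By \eqref{por} we may assume that each ball $B(y,\rho/(2\lambda))$ contains a point $c_y$ at distance more than $\lambda\sigma$ from $W^u_1(y)$. Then $fc_y$ is at distance more than $\sigma$ from $W^u_1(fy)$. Let $\delta<\sigma$ be given by Lemma \ref{homot}, and take $\U$ so small that all $h_t$ move points at most $\delta$.

Let $j\geq0$ and $y\in f^j(|z|\cap W^u_{1/2}(x))$. The map $h=f^jh_tf^{-j}$ moves points at most $\delta$ as well. The orbits of two points stay close up to time $j$ if and only if the orbits of their images under $h_t$ do, up to an error $2\delta$. So $h$ carries the part of $f^jz$ near $y$ to the part of $f^jz_t$ near $h(y)$, and Lemma \ref{homot} compares their colourings. Let $\psi_y$ be the sum of the colourings of $f^jz_t$ at $h(y)$ for $t=\min K$ and $t=\max K$. By that lemma, we can normalize $\psi_y$ so that it vanishes at all points of $B(y,\rho)$ at distance more than $\sigma$ from $|f^jz|\cap W^u_1(y)$.

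Let $w$ lie strictly between the extreme plaques. Since $\psi_x(a)=0$, we have $\psi_x(w)=1$. So there is $y_0\in|z|\cap W^u_1(x)$ with $d(w,y_0)\leq\sigma$ and $\psi_{y_0}(w)=1$. Suppose that $d(f^jw,y_j)\leq\sigma$ and $\psi_{y_j}(f^jw)=1$. Then $\psi_{y_j}$ distinguishes $f^jw$ from $c_{y_j}$. So $\psi_{fy_j}$ distinguishes $f^{j+1}w$ from $fc_{y_j}$, where it vanishes. Hence there is $y_{j+1}\in|f^{j+1}z|$ with
\[
d(f^{j+1}w,y_{j+1})\leq\sigma,\qquad d^u(fy_j,y_{j+1})\leq(\lambda+1)\sigma .
\]
Also $\psi_{y_{j+1}}(f^{j+1}w)=1$, since $\psi_{y_{j+1}}$ too vanishes at $fc_{y_j}$.

For small $\sigma$ the points $f^{-j}y_j$ stay in $W^u_{1/2}(x)$, so the induction continues. They converge to a point $\pi(w)\in|z|$ with
\[
d(f^jw,f^j\pi(w))\leq\sigma+\frac{(\lambda+1)\sigma}{\lambda-1}\leq\eps\qquad(j\geq0).
\]
Uniqueness and continuity of $\pi$ follow from \eqref{one}.
\end{proof}

We call $(B,K)$ a \emph{box} at $(x,z)$. We may shrink $B$, and replace $K$ by a small closed interval which is a neighbourhood of $x$ in $K$. The result is again called a box. Since $h_t\to\mathrm{id}$ as $t\to x$, the proof of (2) shows that $\eps$ can be made arbitrarily small by shrinking $K$.

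\begin{lema}\label{manifold}
The support of a wall of $\W_0$ is an ANR and a homology $(n-1)$-manifold over $\Z$.
\end{lema}

\begin{proof}
Take a box at $(x,z)$. Only countably many points of $K$ fail to be accumulated from both sides, since each is the maximum or minimum of a member of a countable base. By Lemma \ref{perfect} some $t\in K$ is accumulated from both sides. The map $h_t$ identifies a neighbourhood of $x$ in $|z|$ with an open subset of $P_t$, so it suffices to study $P_t$. The set $\Sigma$ is a neighbourhood of $P_t$, and near $P_t$ the map $h_t\pi$ is a retraction onto it. So $P_t$ is an ANR.

Let $y\in P_t$ and let $N\subset\Sigma$ be a cell containing $y$. Take a cell $y\in N'\Subset N$ with $h_t\pi(\overline{N'})\subset N$. For $t'>t$ close to $t$, define $g\colon N'\to N\cap P_t^+$ to be the identity on $P_{t'}^+$ and $h_{t'}\pi$ elsewhere. It is continuous because $h_{t'}\pi$ is the identity on $P_{t'}$. By Lemma \ref{homot}, any given compact subset of $N'\cap P_t^+$ lies in $P_{t'}^+$ when $t'$ is close to $t$, and is then fixed by $g$. As $N'$ is contractible, the inclusion $N'\cap P_t^+\to N\cap P_t^+$ is zero in reduced singular homology. The same holds on the lower side.

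So, in singular homology over $\Z$, the image of $\tilde H_j(N'\setminus P_t)\to\tilde H_j(N\setminus P_t)$ is zero for $j>0$. For $j=0$ it is infinite cyclic, generated by the difference of two points on opposite sides. Alexander duality gives $\tilde H_j(N\setminus P_t)\cong H_c^{n-1-j}(N\cap P_t)$, compatibly with these inclusions. Hence $P_t$ has the local homology of $\R^{n-1}$ at $y$.
\end{proof}

We use three standard facts about homology manifolds (see \cite[V.16]{B} and \cite{W}). The sheaf of top-dimensional cycles mod $2$ is constant with stalk $\Z_2$. A connected one of dimension at least $2$ is not disconnected by a finite set. In dimension $2$ they are surfaces.

\subsection{Singular points}

A point of $A$ is \emph{inner} if it lies on a plaque $P_t$ of some box, with $t\neq\min K,\max K$. Let $F$ be the set of points of $A$ which have no inner iterate.

\begin{lema}\label{finite}
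An invariant set which is covered by finitely many sets $W^u_2(x_i)$ is finite. In particular $F$ is finite.
\end{lema}

\begin{proof}
Suppose that $l$ such sets are used and take $l+1$ distinct points of the invariant set. For large $m$, any two of their images under $f^m$ are in different leaves or at leaf distance more than $4$. This is impossible. Finally, $F$ is invariant, and by compactness of $\W_0$ it lies in the extreme plaques of finitely many boxes.
\end{proof}

\begin{lema}\label{unique}
Each $y\in A\setminus F$ has a neighbourhood contained in $\bigcup_{p\in A}W^s(p)$, and lies on exactly one wall of $\W_0$.
\end{lema}

\begin{proof}
After iterating, $y$ is on a plaque $P_t$ which is not extreme. Then $\Sigma$ is a neighbourhood of $y$, which gives the first statement. By \eqref{one}, $h_t\pi$ fixes every point of $W^u_1(y)\cap\Sigma$. So near $y$ the whole leaf coincides with the homology manifold $P_t$, and any two walls through $y$ agree near $y$.

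Therefore, if $z,z'$ are walls of $\W_0$, the set $(|z|\cap|z'|)\setminus F$ is open and closed in both $|z|\setminus F$ and $|z'|\setminus F$. These two sets are connected, because $n-1\geq2$. So if the supports meet outside $F$, they are equal and $z=z'$.
\end{proof}

In particular the wall $z_t$ of a box is determined by $t$. The map
\[
(v,t)\mapsto(h_t(v),z_t),\qquad v\in|z|\cap W^u_1(x),\ t\in K,
\]
is continuous by Lemma \ref{compact} and compactness of $\U$. Its first component is already injective, by \eqref{one}. Its image is a neighbourhood of $(x,z)$ in $\W_0$, by Proposition \ref{hol}. So it restricts to a homeomorphism from $V\times J$ onto an open subset of $\W_0$, where $V$ is a small connected open neighbourhood of $x$ in $|z|$ and $J\ni x$ is a small relatively open interval of $K$. We call these \emph{charts}. They make $\W_0$ a compact lamination whose leaves are the supports of its walls.

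\begin{lema}\label{measure}
Each minimal set is the support of a transverse invariant measure without atoms.
\end{lema}

\begin{proof}
We follow Plante \cite{Pl}. Unit leaf balls embed isometrically in $M$, so each is covered by a bounded number of leaf balls of radius $1/\lambda$. By iteration, the number of leaf balls of radius $1/3$ needed to cover one of radius $R$ grows at most polynomially in $R$.

Fix $(x,z)$ in the minimal set and a maximal $1$-separated subset of $|z|$. Let $\nu(R)$ be the number of its points in $W^u_R(x)$. By polynomial growth there are $R_k\to\infty$ with $\nu(R_k+10)/\nu(R_k-10)\to1$.

Take finitely many charts which still cover $\W_0$ after shrinking them slightly. In each, give mass $1/\nu(R_k)$ to every $t\in J$ with $z_t=z$ and $d^u(x,t)\leq R_k$. Distinct such $t$ are at leaf distance more than $10$, so the total masses are bounded. Their sum over the shrunken charts is bounded away from zero. Changes of chart preserve these measures except at points $t$ with $|d^u(x,t)-R_k|\leq5$, whose total mass tends to $0$. So a weak limit is a nonzero invariant measure. Its support is closed and saturated, and hence is the minimal set.

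An atom would give the same positive mass to all plaques of one wall. By Lemma \ref{conn} infinitely many of them lie in one chart, which is impossible.
\end{proof}

\subsection{Uniform local product structure}

\begin{prop}\label{lps}
If $\Omega(f)=M$, the projection $\W_0\to M$ is a homeomorphism. The stable leaves form a one-dimensional foliation and the unstable leaves are the supports of the walls. For every $\eps>0$ there is $\delta>0$ such that $d(p,q)<\delta$ implies $W^s_\eps(p)\cap W^u_\eps(q)\neq\emptyset$.
\end{prop}

\begin{proof}
Since $\Omega(f)=M$, forward recurrent points are dense. Such a point belongs to $A$ if it is in the stable set of a point of $A$. So by Lemma \ref{unique} the nonempty set $A\setminus F$ is open in $M$. It is also closed in the connected set $M\setminus F$. Hence $A=M$.

Take a chart $V\times J$ at any $(x,z)\in\W_0$, and a point $y\in V\setminus F$. Choose points $w_k\in P_x^+$ tending to $y$, and walls $z_k$ of $\W_0$ through them. By compactness and Lemma \ref{unique}, $(w_k,z_k)\to(y,z)$. So for large $k$ the point $w_k$ lies on a plaque $P_t$, necessarily with $t>x$. In the same way there are plaques below $P_x$. Thus $x$ is inner. Therefore $F=\emptyset$, and the projection is a homeomorphism by Lemma \ref{unique}.

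Now $(v,t)\mapsto h_t(v)$ is a homeomorphism from $V\times J$ onto an open subset of $M$. It sends $\{v\}\times J$ into a local stable set and $V\times\{t\}$ into a local unstable set. By \eqref{one} these images are open in their leaves. Being a factor of an open subset of $M$, the set $J$ is locally connected. So $x$ has a compact connected neighbourhood in $J$. This is a metrizable ordered continuum, hence an arc. The point $x$ is not an end of it, because it is accumulated from both sides. The last statement follows from the compactness of $M$.
\end{proof}

The proof of Theorem \ref{teo1} is completed in the Appendix.

\section{Dimension three case}\label{sec3}

Here we prove Theorem \ref{teo3}. Suppose that $n=3$, that $H^1(M;\Z_2)=0$, and that $f$ is expansive. Then $M$ is orientable and $H^1(M;\R)=0$. We will orient the lamination transversally and integrate a transverse measure to reach a contradiction.

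By Lemmas \ref{conn} and \ref{manifold}, the support of each wall of $\W_0$ is a connected noncompact surface. It is simply connected, by \eqref{engulf} with $V$ a disc. So it is a plane, and its local sides fit together into two global sides.

A side of $z$ is \emph{free} at $y$ if $(y,z)$ is not a limit of elements $(y_k,z_k)\in\W_0$ with $y_k$ on that side. In a chart this says that $t$ is not accumulated in $K$ from that side. So the property does not depend on $y\in|z|$. By Lemma \ref{perfect} a wall has at most one free side. If it has one, we call it a \emph{boundary wall}.

\begin{lema}\label{full}
After shrinking a box, every point of $A\cap\Sigma$ lies on one of its plaques.
\end{lema}

\begin{proof}
Otherwise there are points $w_k\in A$ tending to $x$, on no plaque of the original box, which lie between $P_{t_k}$ and $P_{t_k'}$ with $t_k,t_k'\to x$. Take walls $z_k$ of $\W_0$ through them, and assume $(w_k,z_k)\to(x,z')$. Let $V'$ be a small connected neighbourhood of $x$ in $|z'|$. Its holonomy image in $|z_k|$ is a connected subset of $B$ containing $w_k$. This image misses $P_{t_k}$, since otherwise \eqref{one} would give $w_k=h_{t_k}\pi(w_k)\in P_{t_k}$. Likewise it misses $P_{t_k'}$. So it lies between these two plaques.

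Letting $k\to\infty$ and using Proposition \ref{box}(2), we get $V'\subset|z|$. By Lemma \ref{unique}, $z'=z$. But then $(w_k,z_k)\in\U$ for large $k$, so $w_k$ is on a plaque.
\end{proof}

Call a chart $V\times J$ \emph{good} if its box satisfies Lemma \ref{full} and there is $r\leq\rho/\lambda$ with $B(x,3r)\subset B$, $\eps<r/10$ and $h_t(V)\subset B(x,r)$ for all $t\in K$. Shrinking $K$ and $V$ gives a good chart at every point of $\W_0$.

Cover $\W_0$ by finitely many good charts. Let $F'$ be the set of points of $A$ with no iterate of the form $h_t(v)$, where $(v,t)$ is in one of these charts and $t$ is neither a maximum nor a minimum of $J$. This set is invariant and contains $F$. It is finite by Lemma \ref{finite}.

Two distinct points of $A$ are \emph{adjacent} if some continuum of a stable leaf meets $A$ in exactly these two points.

\begin{lema}\label{adj}
If $t<t'$ are consecutive in a good chart and $v\in V$, then $h_t(v)$ and $h_{t'}(v)$ are adjacent. Every point $y\notin F'$ of a boundary wall is adjacent to exactly one point $\iota(y)$. This point is also on a boundary wall and outside $F'$.
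\end{lema}

\begin{proof}
Let $y=h_t(v)$ and $y'=h_{t'}(v)$. Each $w\in W^s_1(y)\cap\Sigma$ has $\pi(w)=v$, so $d^s(w,y)\leq2\eps$. Hence a crossing of size $r$ at $y$, which lies in $B$, has one end below all the plaques and the other above them. It meets each plaque $P_{t''}$ exactly at $h_{t''}(v)$. Cutting it at $y$ and then at $y'$ leaves a continuum from $y$ to $y'$ between $P_t$ and $P_{t'}$. By Lemma \ref{full} this continuum contains no other point of $A$.

Adjacency is $f$-invariant. So for the second statement we may assume that $y=h_t(v)$ in one of the chosen charts, with $t$ not extreme in $J$. Say the upper side is free. Then $t$ has an immediate successor $t'\in J$, and $y'=h_{t'}(v)$ is adjacent to $y$. The lower side of $z_{t'}$ is free, so its upper side is not. Thus $t'$ is not extreme in $J$, and $y'\notin F'$.

Suppose a continuum $C'$ of the stable leaf meets $A$ exactly in $\{y,y''\}$, with $y''\neq y,y'$. Since $t$ is accumulated from below, there is $t_0<t$ such that $y''\neq h_{t''}(v)$ for $t_0\leq t''<t$. The set
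\[
G=W^s_1(y)\cap P_{t_0}^+\cap P_{t'}^-\subset W^s_{2\eps}(y)
\]
is open in the stable leaf and contains $y$. Its frontier lies in $\{h_{t_0}(v),y'\}$, which $C'$ misses. So $y''\in G$, contrary to Lemma \ref{full} and the choice of $t_0$.
\end{proof}

Thus $\iota$ is an involution without fixed points which commutes with $f$. Up to iteration it is locally given by $h_{t'}h_t^{-1}$, so it is continuous for the leaf topologies. Since $|z|\setminus F'$ is connected, each boundary wall $z$ has a partner $z^*$ with $\iota(|z|\setminus F')=|z^*|\setminus F'$, and $z^{**}=z$.

\begin{lema}\label{pair}
For every boundary wall, $z^*\neq z$.
\end{lema}

\begin{proof}
Suppose $z^*=z$. Orient $M$, and orient the plane $L=|z|$ as the boundary of its free side. After iterating we may assume that $\iota=h_{t'}h_t^{-1}$ on an open set, where $t<t'$ are consecutive and $z_t=z_{t'}=z$. By Lemma \ref{homot} with integer coefficients, this map carries the orientation of $P_t$ as the boundary of $P_t^+$ to the orientation of $P_{t'}$ as the boundary of $P_{t'}^+$. But the free sides are $P_t^+$ and $P_{t'}^-$. So $\iota$ reverses the orientation of the connected surface $L\setminus F'$.

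The points of $F'$ are periodic, so $L$ contains at most one of them. Suppose it contains one, $p$. Only finitely many walls of $\W_0$ pass through $p$, at most one for each chart of the cover. So some power $f^k$, $k>0$, fixes both $p$ and $z$. Then $f^{-k}$ commutes with $\iota$, and all its orbits in $L$ converge to $p$. Hence $\iota$ does not exchange the two ends of $L\setminus\{p\}$.

In either case $\iota$ extends to an orientation reversing involution of the sphere $L\cup\{\infty\}$ with one or two fixed points. This is impossible: by the theorem of Brouwer, Ker\'ekj\'art\'o and Eilenberg, such an involution is conjugate to a reflection or to the antipodal map (see \cite{CK}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
Choose one wall from each pair $\{z,z^*\}$. Declare the \emph{preferred} side to be the free side of the chosen wall and the non-free side of its partner. Lemma \ref{pair} makes this possible. By Lemma \ref{adj}, two consecutive plaques of a good chart belong to partners. So either both prefer the upper side or both prefer the lower side.

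For $x\in A\setminus F'$ take a good chart at the unique element of $\W_0$ over $x$. By compactness and Lemma \ref{unique}, all elements of $\W_0$ over a small neighbourhood $N_x\subset M\setminus F'$ of $x$ lie in this chart. For $w\in N_x\setminus A$, the sets $\{t:w\in P_t^\pm\}$ are open by Lemma \ref{homot}, and they partition $K$. Hence, if $N_x$ is small, $w$ lies between two consecutive plaques of the chart or on a free side of $P_x$. Put $e_x(w)=1$ if the plaques next to $w$ prefer the upper side, and $e_x(w)=-1$ otherwise. This function is locally constant on $N_x\setminus A$.

Near a point of $A\cap N_x\cap N_{x'}$, the two charts have the same plaques with the same pairs of sides. So their orders agree or are opposite there, and $e_xe_{x'}$ is accordingly $1$ or $-1$. Thus $e_xe_{x'}$ extends to a locally constant function on $N_x\cap N_{x'}$. These functions, together with the $e_x$ on $N_x\cap(M\setminus A)$, form a \v Cech cocycle for the cover of $M\setminus F'$ by the sets $N_x$ and $M\setminus A$. Since $F'$ is finite, $H^1(M\setminus F';\Z_2)=H^1(M;\Z_2)=0$. So, taking the $N_x$ connected, we can reverse some of the orders so that all of them agree along $A\setminus F'$.

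Let $\mu$ be the measure of Lemma \ref{measure} on a minimal set $\mathcal M$. Define
\[
u_x(w)=\mu\{t\in J: w\in P_t^+\},\qquad w\in N_x .
\]
This function is continuous because $\mu$ has no atoms, and it is locally constant off $A$. Since $\mu$ is invariant and the orders agree, $u_x-u_{x'}$ is locally constant on $N_x\cap N_{x'}$. Using the zero function on $M\setminus A$, we get a real cocycle for the same cover. As $H^1(M\setminus F';\R)=0$, there is a continuous $u\colon M\setminus F'\to\R$ with $u-u_x$ constant on each $N_x$.

The function $u$ is locally constant along plaques, so it is constant on $|z|\setminus F'$ for each wall $z$ of $\W_0$. By minimality it is constant on the projection of $\mathcal M$ with $F'$ removed. Let $x$ be a point of that set. Since $\mu$ has no atoms, there are $t<t'$ in its support, arbitrarily close to $x$, such that the interval between them has positive measure. Then $u(t)\neq u(t')$, a contradiction.
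\end{proof}

\section{Appendix}

We deduce Theorem \ref{teo1} from Proposition \ref{lps}. The corresponding step is sketched in \cite{ABP}. We give a proof because our unstable leaves are so far only homology manifolds. The use of a transverse measure follows Hiraide's proof of the Franks--Newhouse theorem \cite{H3}. We quote the following results.
\begin{itemize}
\item[(a)] An expansive homeomorphism with the last property of Proposition \ref{lps} has the pseudo orbit tracing property. If moreover the space is connected and all points are nonwandering, it is mixing and all unstable sets are dense (\cite{R} and the spectral decomposition, see \cite{AH}).
\item[(b)] A closed manifold homotopy equivalent to $\T^n$ is homeomorphic to $\T^n$ (\cite{HsW} for $n\geq5$, \cite{FQ} for $n=4$, and \cite{Wa} with Perelman's proof of the Poincar\'e conjecture for $n=3$).
\item[(c)] An expansive homeomorphism of $\T^n$ with the pseudo orbit tracing property is conjugate to a linear Anosov diffeomorphism \cite{H1}.
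\end{itemize}

\begin{proof}[Proof of Theorem \ref{teo1}]
By (a), $\W_0\cong M$ is a minimal set. So Lemma \ref{measure} gives measures on the stable leaves which have full support, have no atoms, and are invariant under sliding along unstable plaques.

Suppose first that the stable foliation is orientable. Moving along it at unit speed for these measures defines a continuous flow $\varphi$ on $M$, which maps unstable leaves homeomorphically onto unstable leaves. Fix an unstable leaf $L$ and define
\[
\Phi\colon L\times\R\to M,\qquad \Phi(y,t)=\varphi_t(y).
\]
Consider a flow box $\{\varphi_s(v):v\in V,\ |s|<\delta\}$, with $V$ a small connected open subset of an unstable leaf. Its preimage is the disjoint union of the open sets $\{(\varphi_{-t}(v),t+s):v\in V,\ |s|<\delta\}$, over those $t$ with $\varphi_{-t}(V)\subset L$. Each is mapped homeomorphically onto the flow box. Thus $\Phi$ is a covering map.

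By \eqref{engulf} and Lemma \ref{manifold}, every compact subset of $L$ is contractible in $L$. So $\Phi$ is the universal covering and $M$ is aspherical. Deck transformations commute with the lifted flow and permute the sets $L\times\{t\}$. So they have the form $(y,t)\mapsto(g(y),t+c)$. If $c=0$ then $g$ is the identity, since $\Phi$ is injective on $L\times\{0\}$. Hence $\pi_1(M)$ embeds in $\R$, and being finitely generated it is free abelian. So $M$ is homotopy equivalent to a torus, whose dimension is $n$ by mod $2$ homology. Now (a), (b) and (c) give the result.

Suppose finally that the stable foliation is not orientable. The argument above applies to the natural lift of $f$ to the orientation cover. So we may identify that cover with $\T^n$, and the lift with a hyperbolic automorphism $T$ whose stable space is a line. The deck involution $\theta$ commutes with $T$.

Write a lift of $\theta$ to $\R^n$ as $S+u$, with $S$ linear and $u$ periodic. Then $ST=TS$ and $Tu-u\circ T$ is constant. After subtracting a constant from $u$ we have $Tu=u\circ T$. This forces $u=0$, because $u$ is bounded and $T$ is hyperbolic. So $\theta$ is affine. It reverses the stable orientation and $S^2=I$, so $S=-I$ on the stable line. That line is dense in $\T^n$, hence $S=-I$. Then $\theta$ has a fixed point, which is impossible for a nontrivial deck transformation.
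\end{proof}

\end{document}
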